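\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{historicaltheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cE}{\mathcal E^1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title{Constant Scalar Curvature K\"ahler Metrics\\ on Log Canonical Pairs}
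\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
We prove that a K\"ahler class on a compact log canonical pair contains
a constant scalar curvature K\"ahler (cscK) metric whenever the Mabuchi
functional is proper modulo automorphisms. The metric has finite energy
and is smooth away from the singular set and the boundary. We also show
that the cscK metrics are exactly the minimizers of the functional, and
that they are unique modulo automorphisms. This carries the existence
theorem of Chen--Cheng beyond klt singularities, to a setting where the
reference volume is infinite and the potentials are unbounded.
\end{abstract}

\tableofcontents

\section{Introduction}
Calabi asked which K\"ahler classes contain a constant scalar curvature
K\"ahler (cscK) metric. On a compact manifold the answer is given by the
Mabuchi functional. Berman--Berndtsson \cite{BB} proved that cscK metrics
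are unique modulo automorphisms, and Berman--Darvas--Lu \cite{BDL20},
building on \cite{DR}, proved that their existence makes the functional
proper. The opposite direction is the following theorem \cite{CC1,CC2}.

\begin{historicaltheorem}[Chen--Cheng]
Let $(X,\omega)$ be a compact K\"ahler manifold. If the Mabuchi functional
is proper modulo $\operatorname{Aut}_0(X)$, then $[\omega]$ contains a
cscK metric. Every finite energy minimizer of the functional is smooth.
\end{historicaltheorem}

Tian--Zheng \cite{TZ} recently obtained the existence statement on toric
manifolds from the pseudo-Calabi flow $\partial_t\varphi=F+P$ of
Chen--Zheng \cite{CZ}. Here $F$ is the logarithmic volume ratio and $P$
solves a linear elliptic equation. Both terms are controlled by the
entropy and the energy. Our subject is the stationary form of this
system on singular spaces, where such control is only local.

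Let $X$ be a connected normal compact complex space of dimension $n$ with
a K\"ahler form $\omega$. Let $D$ be an effective $\Q$-divisor such that
$K_X+D$ is $\Q$-Cartier. With $dd^c:=i\partial\bar\partial$, put
\[
 X^\circ:=X_{\rm reg}\setminus\operatorname{Supp}D,\quad
 V:=\int_X\omega^n,\quad \omega_\varphi:=\omega+dd^c\varphi,\quad
 \MA(\varphi):=V^{-1}\omega_\varphi^n.
\]
We write $\tr_\varphi$ for the trace with respect to $\omega_\varphi$, and
$\Delta_\varphi:=\tr_\varphi dd^c$. A smooth Hermitian metric on $K_X+D$
determines a volume form $\mu$ on $X^\circ$, whose Ricci form $\theta$
extends smoothly to $X$. The cscK equation on $X^\circ$ is
\begin{equation}\label{eq:csck}
 \MA(\varphi)=e^F\mu,\qquad
 \Delta_\varphi F=\tr_\varphi\theta-\underline R,\qquad
 \underline R:=\frac nV\int_X\theta\wedge\omega^{n-1}.
\end{equation}
On the space $\cE$ of finite energy potentials, the Mabuchi functional is
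\begin{equation}\label{eq:mabuchi}
 \cM(\varphi):=\int_X F\,\MA(\varphi)-E^\theta(\varphi)
                 +\underline R\,E(\varphi).
\end{equation}
The energies $E$ and $E^\theta$ are recalled in Section~\ref{sec:prelim}.

The pair $(X,D)$ is klt when $\mu$ has finite mass, and the existence
problem has been studied intensively in that case. Zheng \cite{Zheng}
treated cone metrics along a smooth divisor. Coercivity of $\cM$ was shown
to give a singular cscK metric on smoothable klt varieties by
Pan--T\^o--Trusiani \cite{PTT}, and on klt varieties with a resolution of
Fano type by Pan--T\^o \cite{PT}, using Boucksom--Jonsson--Trusiani
\cite{BJT}. Liu \cite{Liu} has now removed these additional assumptions
for klt varieties.

The natural range of the problem is larger. A K-semistable polarized
normal $\Q$-Gorenstein variety is log canonical \cite{Odaka}, but it need
not be klt. Log canonical pairs include quasi-projective manifolds with
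cusps and the normalizations of stable varieties. When $K_X+D$ is ample,
Berman--Guenancia \cite{BG} constructed a K\"ahler--Einstein metric of
finite energy. For smooth $X$, see Auvray \cite{Auvray} on metrics of
Poincar\'e type and Xiao \cite{Xiao} on the K-energy twisted by a divisor.
We know of no general existence theorem for cscK metrics on pairs that are
not klt. There the measure $\mu$ has infinite mass, the potential of the
expected metric is unbounded, and a bound on the entropy no longer
prevents a loss of energy at the singular set.

From now on $(X,D)$ is log canonical. Let $G:=\operatorname{Aut}_0(X,D)$,
and fix the $\omega$-psh function $\rho\le-1$ of \eqref{eq:rho}, which has
logarithmic poles along $X\setminus X^\circ$.

\begin{definition}\label{def:csck}
A potential $\varphi\in\cE$ is cscK if it is smooth on $X^\circ$, solves
\eqref{eq:csck} there with $\omega_\varphi>0$, and for every $b\ge1$ there
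are $w_b\in\cE$ and $C_b$ such that
\begin{equation}\label{eq:tame}
 b\,(|\varphi|+|F|)\le C_b-\max\{w_b,\rho\}\qquad\text{on }X^\circ.
\end{equation}
\end{definition}
Thus $\varphi$ and $F$ are dominated by finite energy potentials and are
$o(|\rho|)$. In particular, the volume form has exactly the pole orders
prescribed by $D$. We call a set of potentials bounded if the Aubin
functional $J_\omega$ of Section~\ref{sec:prelim} is bounded on it.

\begin{definition}
The functional $\cM$ is proper modulo $G$ if it is bounded below and
$\inf_{g\in G}J_\omega(g\cdot\varphi)$ is bounded on each of its sublevel
sets. Here $g\cdot\varphi$ is a potential of $g^*\omega_\varphi$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $(X,D)$ be a compact log canonical pair with a K\"ahler form $\omega$.
If the Mabuchi functional is proper modulo $G$, then $[\omega]$ contains a
cscK metric.
\end{theorem}

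This is a consequence of the following description of all cscK metrics.

\begin{theorem}\label{thm:var}
Let $(X,D)$ be a compact log canonical pair with a K\"ahler form $\omega$.
\begin{enumerate}
\item[(i)] A potential in $\cE$ minimizes $\cM$ if and only if it is cscK.
\item[(ii)] A cscK potential exists if and only if $\cM$ has a bounded
minimizing sequence.
\item[(iii)] If $\varphi_0,\varphi_1$ are cscK, then
$\omega_{\varphi_1}=g^*\omega_{\varphi_0}$ for some $g\in G$.
\end{enumerate}
\end{theorem}

We do not prove that existence implies properness, and we do not
determine the asymptotics of the metric beyond \eqref{eq:tame}.

We give two applications. For smooth minimal models, the existence of cscK
metrics near the canonical class is due to Jian--Shi--Song \cite{JSS} and
Sj\"ostr\"om Dyrefelt \cite{SD}.

\begin{corollary}\label{cor:minimal}
Suppose that $[\omega]=2\pi c_1(K_X+D)+[\gamma]$, where $\gamma$ is a
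smooth closed semipositive form on $X$ with
$n^2\int\gamma\wedge\omega^{n-1}<V$. Then $[\omega]$ contains a cscK
metric. In particular, if $K_X+D$ is nef and $(K_X+D)^n>0$, then
$2\pi c_1(K_X+D)+\eps[\omega_0]$ contains a cscK metric for every K\"ahler
form $\omega_0$ and all small $\eps>0$.
\end{corollary}

The second application extends the existence statement of \cite{TZ} to
polytopes on which some facets carry no boundary measure. Such polytopes
arise in Donaldson's conjectural decomposition of unstable toric varieties
\cite{Don}. Let $X$ be a smooth toric variety with moment polytope $\Delta$
and lattice boundary measure $d\sigma$. For a toric divisor $D=\sum d_rD_r$
with $0\le d_r\le1$, let $d\sigma_D$ equal $(1-d_r)d\sigma$ on the $r$-th
facet, and put
$\mathcal L_D(f):=\int_{\partial\Delta}f\,d\sigma_D
-\underline R\int_\Delta f\,dx$.

\begin{corollary}\label{cor:toric}
Fix $x_*\in\Delta^\circ$. Suppose that $\mathcal L_D$ vanishes on affine
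functions, and that for some $c>0$ we have
$\mathcal L_D(f)\ge c\int_\Delta f\,dx$ for all continuous convex $f\ge0$
with $f(x_*)=0$. Then $(X,D)$ has a torus invariant cscK metric in the
given class.
\end{corollary}

The proof has three ingredients. First, we replace $\mu$ by the finite
measure $e^{\delta\rho}\mu$ and smooth the system on a resolution. We
obtain estimates on $X^\circ$ that are uniform in $\delta$, assuming only
that $|\varphi|+\log(1+|F|)$ has bounded mean. This uses auxiliary
Monge--Amp\`ere equations as in \cite{CC1,GPT} and a barrier argument in the
spirit of Di Nezza--Lu \cite{DL17}.

Second, the change of measure destroys the convexity of the functional.
It does, however, keep an upper bound for the scalar curvature. We show
that this suffices to compare a solution with the potentials lying above
it. Since $\cM$ ignores constants, every solution is then almost a
minimizer. The comparison passes through an equation of Aubin--Yau type,
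a regularization that goes back to Berman \cite{Berman} and that
Darvas--Zhang \cite{DZ} applied to the K-energy.

Third, the resulting a priori bound allows us to solve for the term $P$ by
Leray--Schauder degree, with no use of the linearized operator. Energy may
be lost as $\delta\to0$. This does no harm, because the same comparison
shows directly that the limit is a minimizer.

Section~\ref{sec:prelim} sets up the functional and proves its convexity.
Section~\ref{sec:estimates} contains the estimates, and
Section~\ref{sec:inequality} the comparison inequality. Existence and
regularity are proved in Section~\ref{sec:existence}, and uniqueness in
Section~\ref{sec:uniqueness}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Log canonical pairs}
Fix a functorial log resolution $Y\to X$ that is an isomorphism over
$X^\circ$. The group $G$ acts on $Y$, and $Z:=Y\setminus X^\circ=\bigcup Z_i$
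is a simple normal crossing divisor. We work on $Y$ and omit pullbacks from
the notation. Let $s_i$ be a section defining $Z_i$, with $|s_i|\le1$ and
$dd^c\log|s_i|^2=2\pi[Z_i]-\Theta_i$. For a smooth volume form $dV$,
\begin{equation}\label{eq:mu}
 \mu=\prod_i|s_i|^{2a_i}dV,\qquad
 \theta=\Ric(dV)+\sum_ia_i\Theta_i,\qquad a_i\ge-1.
\end{equation}
Since $D$ is effective, $a_i>0$ only if $Z_i$ is exceptional, and then
$\int_{Z_i}\omega^{n-1}=0$. We may choose the Hermitian metrics and numbers
$c_i>0$ so that $\omega_Y:=\omega-\sum c_i\Theta_i$ is K\"ahler. Put
\begin{equation}\label{eq:rho}
 \rho:=\sum_ic_i\log|s_i|^2-1,\qquad\text{so that }
 \omega+dd^c\rho=\omega_Y\text{ on }X^\circ.
\end{equation}
We write $\omega_\eps:=\omega+\eps\omega_Y$ for $0<\eps\le1$. A smooth closed
real $(1,1)$-form $\eta$ on $Y$ is called admissible if
$\pm\eta\le C\omega$ for some $C$. The form $\theta$ is admissible.
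Everything in this section remains true when $\omega$ is replaced by an
admissible form $\omega'\ge\omega$.

\subsection{Finite energy potentials}
The energies vanish at $0$ and satisfy
\begin{align*}
 E(v)-E(u)&=\frac1{(n+1)V}\sum_{k=0}^n\int(v-u)\,
             \omega_v^k\wedge\omega_u^{n-k},\\
 E^\eta(v)-E^\eta(u)&=\frac1V\sum_{k=0}^{n-1}\int(v-u)\,
             \eta\wedge\omega_v^k\wedge\omega_u^{n-1-k}.
\end{align*}
Put $\bar\eta:=nV^{-1}\int\eta\wedge\omega^{n-1}$ and
$J_\eta:=E^\eta-\bar\eta E$. We also use
\[
 I(u,v):=\int(v-u)(\MA(u)-\MA(v)),\qquad
 K(\psi,u):=E(u)-E(\psi)-\int(u-\psi)\MA(u).
\]
Then $I/(n+1)\le K\le I$ and $J_\omega=K(0,\cdot)$. For smooth $\psi$, the
difference $J_{\omega_\psi}-K(\psi,\cdot)$ is constant and
$J_{\omega_\psi}-J_\omega$ is bounded. If $\sup u=0$, then
\begin{equation}\label{eq:comparable}
 |E(u)|\le\int|u|\MA(u)\le(n+1)|E(u)|,\qquad |E(u)|\le nJ_\omega(u)+C.
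\end{equation}
We rely on the following standard facts.

\smallskip\noindent\textbf{(P1) Energies} \cite{BEGZ,BBEGZ},
\cite[\S1.2]{BJT}. The functional $E$ is upper semicontinuous in $L^1$.
Strong convergence in $\cE$ means $L^1$ convergence together with
convergence of $E$. Monotone limits are strong. For potentials with
$\sup=0$, strong convergence is equivalent to $I(u_j,u)\to0$, and $I$
satisfies the triangle inequality up to a constant factor. For
$u_i\in\cE$ and admissible $\eta_i$, the measure
$\bigwedge_{i=1}^n(\eta_i+dd^cu_i)$ has its cohomological mass and does not
charge $Z$. Its integral against $u_0$ is strongly continuous, and bounded
on normalized bounded sets. Integration by parts is valid, and gives
\begin{equation}\label{eq:monotone}
 \int(v-u)\,\omega_v\wedge T\le\int(v-u)\,\omega_u\wedge T
\end{equation}
when $T$ is a product of $n-1$ positive currents with finite energy
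potentials. If $\sup u=\sup w=0$, then
\begin{equation}\label{eq:sqrt}
 \int|w|\MA(u)\le C+C|E(u)|^{1/2}(|E(u)|+|E(w)|)^{1/2},
\end{equation}
and the same constant works for all the forms $\omega_\eps$.

\smallskip\noindent\textbf{(P2) Monge--Amp\`ere equations}
\cite{EGZ,DP,BG,Tian}. Let $\omega'$ be closed with
$\omega\le\omega'\le C\omega_Y$, and let $0\le f\in L^p(dV)$, $p>1$, have
integral one. The equation $\MA_{\omega'}(u)=f\,dV$ has a bounded solution,
whose oscillation is bounded in terms of $p$ and $\|f\|_{L^p}$, uniformly in
$\omega'$. For $\beta,c>0$, the equation
$(\omega'+dd^cu)^n=ce^{\beta u}f\,dV$ has a unique bounded solution, which
lies above every finite energy subsolution. There is $\alpha>0$ with
$\int e^{-\alpha w}dV\le C$ for all $\omega'$-psh $w$ with $\sup w=0$.

\smallskip\noindent\textbf{(P3) Envelopes} \cite{DDL1,DDL2}. For
$u,v\in\cE$, the largest $\omega$-psh function $P_\omega(u,v)$ below
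$\min\{u,v\}$ lies in $\cE$. Its measure is at most
$\mathbf1_{\{u\le v\}}\MA(u)+\mathbf1_{\{v\le u\}}\MA(v)$. As $L\to\infty$,
$P_\omega(v,u+L)$ increases to $v$ almost everywhere.

\smallskip\noindent\textbf{(P4) Geodesics} \cite{DDL1,BJT}. Two points of
$\cE$ are joined by a psh geodesic, which depends continuously on its
endpoints. The functional $E$ is affine along it. For $\eta\ge0$, the
functionals $E$ and $E^\eta$ are convex along subgeodesics.

\subsection{The Mabuchi functional}
The measure $\mu_*:=c_*(1-\rho)^{-n-1}\mu$ is finite, and we choose $c_*$ so
that its mass is one. The first term of \eqref{eq:mabuchi} is defined on
$\cE$ by
\begin{equation}\label{eq:H}
 H(u):=\Ent(\MA(u)\,|\,\mu_*)-(n+1)\int\log(1-\rho)\MA(u)+\log c_*,
\end{equation}
where $\Ent\in[0,\infty]$ is the relative entropy. Thus $\cM=H-J_\theta$.
For admissible $\chi\ge0$, put $\cM^\chi:=\cM+J_\chi$.

Let $\cC$ be the set of $v\in\cE$ for which $\MA(v)/\mu$ is a bounded
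function with compact support in $X^\circ$. These potentials are bounded by
(P2). Let $\mathcal S$ be the set of smooth $\omega$-psh functions on $Y$
that are constant near $Z$. For $\psi\in\mathcal S$, the form $\omega_\psi$
is admissible.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] $H$ is strongly lower semicontinuous, and
$H\ge-\kappa J_\omega-C_\kappa$ for every $\kappa>0$. If $\MA(u)=e^F\mu$, then
\begin{equation}\label{eq:Fmoment}
 \int\bigl(|F|+\log(1-\rho)\bigr)\MA(u)\le H(u)+C(1+J_\omega(u)).
\end{equation}
\item[(ii)] If $H(u)<\infty$, there are $v_k\in\cC$ with $v_k\to u$ strongly
and $H(v_k)\to H(u)$.
\item[(iii)] $\mathcal S$ is strongly dense in $\cE$.
\item[(iv)] Let $v\in\cC$, and let $\xi\ge0$ be a smooth closed form. The
solutions $v^\eps$ of
$(\omega+\eps\xi+dd^cv^\eps)^n=e^{v^\eps-v}\omega_v^n$ decrease to $v$ as
$\eps\downarrow0$.
\end{enumerate}
\end{lemma}

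\begin{proof}
(i) For $b\ge1$, the function $\ell_b:=-b\log(b-\rho)$ is $\omega$-psh. It
has finite energy, because the capacities of its sublevel sets decay
exponentially. The inequality $K(\ell_b,u)\ge0$ gives
$\int\log(1-\rho)\MA(u)\le b^{-1}J_\omega(u)+C_b$, and this integral is
continuous by (P1). The assertions follow from \eqref{eq:H} and
$x|\log x|\le x\log x+2/e$.

(ii) Take $\sup u=0$. Let $A_k:=\{F\le k,\ \rho\ge-k\}$, and solve
$\MA(v_k)=c_k\mathbf1_{A_k}\MA(u)$ with $\sup v_k=0$. Then $c_k\to1$ and
$H(v_k)\to H(u)$. By \eqref{eq:comparable} and \eqref{eq:sqrt}, the integrals
$\int|v_k|\MA(u)$ are bounded. Hence
\[
 I(u,v_k)\le\int_{Y\setminus A_k}|u|\MA(u)+(c_k-1)\int|v_k|\MA(u)\to0.
\]

(iii) It suffices to approximate a potential $v$ with $-L\le v\le0$. By
\cite{BK}, there are smooth $\omega_{\eps_j}$-psh functions $v_j\downarrow v$
with $\eps_j\to0$. The function $(v_j+\eps_j\rho)/(1+\eps_j)$ is
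$\omega$-psh. Its regularized maximum with $-L-2$ belongs to $\mathcal S$.
These functions are uniformly bounded and converge to $v$ in capacity,
hence strongly.

(iv) Both $v$ and $v^{\eps'}$, for $\eps'<\eps$, are subsolutions of the
equation for $v^\eps$. The decreasing limit solves the equation with
$\eps=0$, so it equals $v$.
\end{proof}

\subsection{Convexity}
We reduce convexity to the smooth case \cite{BB,BDL17}. Similar reductions
appear in \cite{DL22,PTT}.

\begin{proposition}\label{prop:convex}
For admissible $\chi\ge0$, the functional $\cM^\chi$ is convex along psh
geodesics in $\cE$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}(i),(ii) and (P4), it suffices to prove
$\cM^\chi(u_t)\le(1-t)\cM^\chi(u_0)+t\cM^\chi(u_1)$ for $u_0,u_1\in\cC$.
Apply Lemma~\ref{lem:basic}(iv) to the endpoints, with $\xi=\omega_Y$. The
geodesics $u_t^\eps$ for the K\"ahler forms $\omega_\eps$ are uniformly
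bounded and decrease to $u_t$. A subscript $\eps$ will refer to
$\omega_\eps$.

For bounded $u$, \eqref{eq:mu} and the Poincar\'e--Lelong formula give
\[
 \cM^\chi_\eps(u)=\cM_Y(u)+E_\eps^\chi(u)
 -\frac{2\pi}{V_\eps}\sum_ia_i\sum_{k=0}^{n-1}\int_{Z_i}
 u\,(\omega_\eps+dd^cu)^k\wedge\omega_\eps^{n-1-k}+c_\eps E_\eps(u)+c_\eps'.
\]
Here $\cM_Y$ is the K-energy of $(Y,\omega_\eps)$, which is convex along
finite energy geodesics by \cite{BDL17}. The inner sum is a positive
multiple of the energy of $u|_{Z_i}$, and $u_t^\eps|_{Z_i}$ is a subgeodesic.
So the terms with $a_i\le0$ are convex. Those with $a_i>0$ are bounded by
$C\int_{Z_i}\omega_\eps^{n-1}=O(\eps)$. The desired inequality therefore holds
for $\cM_\eps^\chi(u_t^\eps)$ up to an error $O(\eps)$.

Let $\eps\to0$. The energies and the measures converge by the
Bedford--Taylor theorem. The Chern--Levine--Nirenberg inequality bounds
$\int|\rho|\MA_\eps(u_t^\eps)$, so the integrals of $\log(1-\rho)$ converge
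too. The entropy relative to $\mu_*$ is lower semicontinuous, and at the
endpoints it converges by bounded convergence.
\end{proof}

\section{A priori estimates}\label{sec:estimates}
For $0\le\delta\le1$ and $0<\eps\le1$, put
\begin{equation}\label{eq:measures}
 \mu_\delta:=e^{\delta\rho}\mu,\qquad
 \mu_{\delta,\eps}:=e^{-\delta}\prod_i(|s_i|^2+\eps)^{a_i+\delta c_i}dV
 =:e^{\ell}\omega_Y^n.
\end{equation}
There is a fixed $N$ with $|\ell|\le-N\rho$ and
$|dd^c\ell|_{\omega_Y}\le Ce^{-N\rho}$. For each $\delta>0$, the functions
$e^\ell$ are dominated, for all $\eps$, by a single function in some $L^p$
with $p>1$.

Let $\vartheta$ be a smooth closed form with
$\pm\vartheta\le A_0\omega_\eps$, where $A_0\ge1$. We study smooth solutions on
$Y$ of
\begin{equation}\label{eq:approx}
 \MA_\eps(u)=e^F\mu_{\delta,\eps},\qquad
 \Delta_uF=\tr_u\vartheta-\bar\vartheta_\eps,\qquad\sup u=0.
\end{equation}
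In this section $\omega_u:=\omega_\eps+dd^cu>0$, and we drop the subscript
$\eps$ from $\MA$, $E$ and $\bar\vartheta$. The size of a solution is
\begin{equation}\label{eq:size}
 \Lambda(u):=\int\bigl(|u|+\log(1+|F|)\bigr)\MA(u).
\end{equation}
We assume throughout that $\Lambda(u)\le R$. Constants may depend on $A_0$
and $R$, but not on $\delta$ or $\eps$ unless we say so.

\subsection{\texorpdfstring{$C^0$}{C0} bound of the volume form}
\begin{proposition}\label{prop:C0}
For every $b\ge1$ there is an $\omega_\eps$-psh function $w$ with $\sup w=0$
such that
\begin{equation}\label{eq:C0}
 b\,(|u|+|F|)\le C_b-w,\qquad E(w)\ge-C_b,\qquad w\ge\rho-C_b.
\end{equation}
If $\delta>0$, then also $|u|+|F|\le C(\delta)$.
\end{proposition}

\begin{proof}
Put $A:=bA_0+1$ and $B:=(2A)^n$. Since $\Lambda(u)\le R$, there is
$L=L(B,R)$ such that $\{|u|+|F|>L\}$ has $\MA(u)$-measure at most $1/(2B)$.
Hence there is a smooth function $f$ with $1/2\le f\le B+1$ and
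$\int f\MA(u)=1$, such that $f>B$ on $\{|u|+|F|\ge L+1\}$. By Yau's theorem,
solve
\[
 \MA(w)=f\,\MA(u),\qquad\sup w=0.
\]
Using $|\bar\vartheta|\le nA_0$ and the arithmetic--geometric mean
inequality, we get
\[
 \Delta_u(\pm bF-Au+w)\ge\tr_u\omega_w-2nA\ge n(f^{1/n}-2A).
\]
At a maximum point $f\le B$, so $|u|+|F|<L+1$ there. Thus
$\pm bF-Au+w\le A(L+1)$ on $Y$, which is the first inequality. By
\eqref{eq:comparable} and \eqref{eq:sqrt},
\[
 |E(w)|\le\int|w|\MA(w)\le(B+1)\int|w|\MA(u)\le C(1+|E(w)|^{1/2}).
\]
This bounds both $|E(w)|$ and $\int|w|\MA(w)$.

Next we claim that
\begin{equation}\label{eq:skoda}
 \int e^{-qw}dV\le C_q\qquad\text{for every }q>0.
\end{equation}
Put $m:=\int(1-w)\MA(w)\le C$, and solve $\MA(\psi)=m^{-1}(1-w)\MA(w)$ with
$\sup\psi=0$. Let $\lambda\ge1$. At a minimum point of $\lambda w-\psi$ we
have $\lambda\omega_w\ge\omega_\psi$, so $1-w\le m\lambda^n$ there. Hence
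$\lambda w\ge\psi-m\lambda^{n+1}$ on $Y$, and \eqref{eq:skoda} follows from
the last assertion of (P2).

Since $F\le C-w$, we have
\begin{equation}\label{eq:MAw}
 \MA(w)\le Ce^{-w}\mu_{\delta,\eps}\le Ce^{-w-N\rho}dV.
\end{equation}
For fixed $\delta>0$, the middle term is bounded in some $L^{p'}$ with $p'>1$,
by \eqref{eq:skoda}. Then (P2) gives $|w|\le C(\delta)$, and the last
assertion follows.

For the lower bound on $w$, solve $\MA(v)=c\,e^{-(1+2N)w}dV$ with $\sup v=0$.
By \eqref{eq:skoda} and (P2), $c\ge C^{-1}$ and $v\ge-C$. The function
$w-(\rho+v)/2$ attains its minimum in $X^\circ$. At that point
$\omega_w\ge\omega_v/2$, and \eqref{eq:MAw} gives $e^{-2Nw}\le Ce^{-N\rho}$.
So $w-\rho/2\ge-C$ there. Therefore $w\ge(\rho+v)/2-C\ge\rho-C$ on $Y$.
\end{proof}

\subsection{Higher order estimates}
The next proof follows the integral method of Chen--Cheng \cite{CC1}, with
the barrier $\rho$ inserted as in \cite{PT}. The unboundedness of $u$ and $F$
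is absorbed by the consequence
\begin{equation}\label{eq:sublog}
 |u|+|F|\le C_a-a\rho\qquad\text{for every }a>0
\end{equation}
of Proposition~\ref{prop:C0}.

\begin{proposition}\label{prop:higher}
On each compact subset of $X^\circ$, we have $\omega_u\ge C^{-1}\omega_Y$ and
$\|u\|_{C^k}\le C_k$ for every $k$. The constants also depend on the compact
set and on bounds for the derivatives of $\vartheta$.
\end{proposition}

\begin{proof}
\textbf{$L^p$ bound of the metric.}
Let $S:=\tr_{\omega_Y}\omega_u$, and let $\Delta_Y$ be the Laplacian of
$\omega_Y$. We show that $S$ is bounded in $L^p_{\rm loc}(X^\circ)$ for every
$p\ge2$. For $n=1$ this is clear from \eqref{eq:sublog}, so let $n\ge2$. The
Aubin--Yau inequality reads
$\Delta_u\log S\ge S^{-1}\Delta_Y(F+\ell)-C\tr_u\omega_Y$. On $X^\circ$, put
\[
 q:=\log S-(p+1)F-A(u-\rho),\qquad Q:=pF+A(u-\rho)-\ell.
\]
We have $\Delta_u(u-\rho)\le n-\tr_u\omega_Y$ and
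$|\Delta_uF|\le C(1+\tr_u\omega_Y)$. Moreover,
$\Delta_Y(F+\ell)\ge p^{-1}\Delta_YQ-p^{-1}AS-Ce^{-N\rho}$. For large
$A\ge N+1$ it follows that
\begin{equation}\label{eq:q}
 \Delta_uq\ge\frac{\Delta_YQ}{pS}+\tr_u\omega_Y-C-\frac{Ce^{-N\rho}}S.
\end{equation}
We integrate against $e^{pq}\MA(u)$. Since $e^q$ vanishes to high order along
$Z$, there are no boundary terms. The left side gives
$-p\int e^{pq}|\nabla q|_u^2\MA(u)$. For the first term on the right, note
that $e^{pq}S^{-1}\MA(u)=e^{(p-1)q-Q}\omega_Y^n$, and
\begin{align*}
 \int e^{(p-1)q-Q}\Delta_YQ\,\omega_Y^n
 &=\int e^{(p-1)q-Q}\bigl(|\nabla Q|_Y^2
       -(p-1)\langle\nabla q,\nabla Q\rangle_Y\bigr)\omega_Y^n\\
 &\ge-\frac{(p-1)^2}4\int e^{pq}|\nabla q|_u^2\MA(u).
\end{align*}
Here we used $|\nabla q|_Y^2\le S|\nabla q|_u^2$. After division by $p$, this
term is absorbed by the left side. By \eqref{eq:sublog} with small $a$,
\[
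 e^{-N\rho}S^{-1}\le Ce^{-q},\qquad
 (\tr_u\omega_Y)^{n-1}\ge V_\eps^{-1}Se^{-F-\ell}\ge C^{-1}e^q.
\]
Consequently,
\[
 \int e^{(p+\frac1{n-1})q}\MA(u)\le C\int\bigl(e^{pq}+e^{(p-1)q}\bigr)\MA(u).
\]
Young's inequality bounds $\int e^{pq}\MA(u)$, and the claim follows.

\textbf{Pointwise bound.}
Work in a coordinate ball compactly contained in $X^\circ$. Write
$\omega_u=dd^c\phi$, and subtract a local potential of $\vartheta$ from $F$.
The resulting function $f$ is bounded and satisfies
\[
 \Delta_uf=-\bar\vartheta,\qquad\log\det(\phi_{i\bar j})=f+k,
\]
where $k$ is bounded with all its derivatives. Both
$S_0:=\sum\phi_{i\bar i}$ and $T_0:=\sum\phi^{i\bar i}$ are bounded in every
$L^p$. Since $\Ric(\omega_u)=-dd^c(f+k)$, the Bochner formula gives, in
normal coordinates for $\omega_u$,
\[
 e^{-f/2}\Delta_u\bigl(e^{f/2}|\nabla f|_u^2\bigr)
 =\bigl|f_{ij}+\tfrac12f_if_j\bigr|^2+|f_{i\bar j}|^2
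   -k_{i\bar j}f_{\bar i}f_j-\tfrac12\bar\vartheta|\nabla f|_u^2.
\]
Differentiating the determinant twice gives
$\Delta_uS_0\ge-S_0|dd^cf|_u-C$. Thus $U:=1+S_0+e^{f/2}|\nabla f|_u^2$
satisfies $\Delta_uU\ge-C(1+S_0+T_0)U$. For a cutoff $\zeta$ and $m\ge2$, we
obtain
\[
 \int|\nabla(\zeta U^{m/2})|_u^2
 \le Cm\int(\zeta^2+|D\zeta|^2)(1+S_0+T_0)U^m.
\]
By H\"older's inequality, the left side controls the squared Euclidean
$W^{1,2p/(p+1)}$ norm of $\zeta U^{m/2}$. The right side is controlled by the
squared $L^{2p/(p-1)}$ norm of $U^{m/2}$. For $p>2n$, the Sobolev exponent of
$2p/(p+1)$ exceeds $2p/(p-1)$. Moser iteration and the usual interpolation
therefore bound $U$ on a smaller ball by its $L^1$ norm. That norm is
locally bounded, by the Caccioppoli inequality for $f$.

Now $\omega_u$ is uniformly equivalent to the Euclidean metric and $f$ is
uniformly Lipschitz. The $C^{2,\alpha}$ estimate of \cite{Wang} applies to
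$\phi$. Schauder estimates for the two equations give the remaining bounds.
\end{proof}

The proofs use no relation between $\vartheta$ and the measure. Applied to
the manifold $(Y,\omega_\eps)$, with $Z$ empty, they also give global bounds
for $u$ and $F$ in every $C^k(Y)$, with constants depending on $\delta$ and
$\eps$.

\begin{corollary}\label{cor:compact}
Let $u_j$ solve \eqref{eq:approx} with $\eps_j\downarrow0$,
$\delta_j\to\delta$ and $\vartheta_j\to\vartheta$ in $C^\infty(Y)$, with fixed
$A_0$ and $R$. A subsequence converges in $L^1(Y)$ and in
$C^\infty_{\rm loc}(X^\circ)$ to some $\varphi\in\cE$ with $\sup\varphi=0$. It
satisfies \eqref{eq:tame} and, on $X^\circ$,
\begin{equation}\label{eq:limit}
 \omega_\varphi>0,\qquad\MA(\varphi)=e^F\mu_\delta,\qquad
 \Delta_\varphi F=\tr_\varphi\vartheta-\bar\vartheta.
\end{equation}
If $\delta_j=\delta>0$, then $\varphi$ and $F$ are bounded, and along the
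subsequence
\begin{equation}\label{eq:sizelimit}
 \lim\Lambda(u_j)\le H(\varphi)+C(1+J_\omega(\varphi)),
\end{equation}
with $C$ depending only on the background.
\end{corollary}

\begin{proof}
Fix $b$, and let $w$ be an $L^1$ limit of the functions $w_j$ in
\eqref{eq:C0}. For each $L$, the functions
$\max\{(\sup_{k\ge j}w_k)^*,-L\}$ decrease to $\max\{w,-L\}$, and their
energies for $\omega_{\eps_j}$ are at least $-C_b$. Hence $w\in\cE$. The
inequalities \eqref{eq:C0} pass to the limit, and give $\varphi\in\cE$ and
\eqref{eq:tame}. For fixed $\delta>0$, dominated convergence gives
\[
 \Lambda(u_j)\to\int\bigl(|\varphi|+\log(1+|F|)\bigr)\MA(\varphi).
\]
Since $\log(1+|F|)\le|F+\delta\rho|+\log(1-\rho)$, the bound
\eqref{eq:sizelimit} follows from \eqref{eq:comparable} and
\eqref{eq:Fmoment}.
\end{proof}

\section{A variational inequality}\label{sec:inequality}
Let $\chi\ge0$ be admissible, let $0\le\delta\le1$, and put
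\begin{equation}\label{eq:vartheta}
 \vartheta:=\theta+\delta\omega-\chi.
\end{equation}
For this form, a solution of \eqref{eq:limit} has scalar curvature
$\bar\vartheta+\tr_\varphi(\chi-\delta\omega_Y)$. The last term has the wrong
sign for convexity. It has the right sign for variations that increase the
potential, and this is what we use.

\begin{proposition}\label{prop:inequality}
Let $\varphi\in\cE$ be smooth on $X^\circ$ and solve \eqref{eq:limit}, with
$\sup\varphi=0$ and $\vartheta$ as in \eqref{eq:vartheta}. Assume
\eqref{eq:tame} if $\delta=0$, and assume that $\varphi$ and $F$ are bounded
if $\delta>0$. Then
\begin{equation}\label{eq:inequality}
 \cM^\chi(\varphi)\le\cM^\chi(v)+n\delta\bigl(E(v)-E(\varphi)\bigr)
 \qquad\text{for all }v\in\cC\text{ with }v\ge1.
\end{equation}
In particular, every cscK potential minimizes $\cM$ on $\cE$.
\end{proposition}

We have no control of the Ricci curvature of $\omega_\varphi$ near $Z$, so we
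cannot differentiate the functional at $\varphi$. We first pass to a nearby
metric whose twisted Ricci curvature is bounded below.

\subsection{Regularization}
Choose $A\ge2$ with $\xi:=A\omega-\vartheta\ge\omega$. By hypothesis there is
$w\in\cE$, constant if $\delta>0$, such that
\[
 \rho-C\le w\le-A(|\varphi|+|F|).
\]
In particular $H(\varphi)<\infty$. Let $\tau\in(0,1/2)$ be so small that
$\omega':=\omega+\tau\xi\le2\omega$. A prime denotes a quantity formed with
$\omega'$. Constants in this section do not depend on $\tau$.

\begin{lemma}\label{lem:regularize}
There is $u\in\cE(\omega')$ such that $\alpha:=\omega'+dd^cu$ satisfies
\begin{equation}\label{eq:step}
 \alpha^n=e^h\omega_\varphi^n,\qquad
 h:=\frac{u-\varphi}\tau-A\varphi-F.
\end{equation}
Moreover, $u\ge\varphi+\tau w$ and $h\le\tau\bar\xi$. With $g:=h+F$, the
signed measure $\Sigma:=n(\vartheta-dd^cg)\wedge\alpha^{n-1}$ satisfies
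\begin{equation}\label{eq:TV}
 \int|\Sigma-\bar\vartheta'\alpha^n|\le C\tau.
\end{equation}
\end{lemma}

\begin{proof}
The function $\varphi+\tau w$ is a finite energy subsolution of
\eqref{eq:step}, since $\omega'+dd^c(\varphi+\tau w)\ge\omega_\varphi$ and
$w\le A\varphi+F$. As in \cite{BG}, multiply the right side of
\eqref{eq:step} by the indicator functions of a compact exhaustion of
$X^\circ$. By (P2), the corresponding solutions decrease and stay above
$\varphi+\tau w$. Their limit $u$ has finite energy, is locally bounded on
$X^\circ$, and solves \eqref{eq:step}. From the definition of $\xi$,
\begin{equation}\label{eq:ddcg}
 dd^cg-\vartheta=\tau^{-1}\alpha-(\tau^{-1}+A)\omega_\varphi.
\end{equation}

The mixed Monge--Amp\`ere inequalities \cite{Dinew} give
\[
 \alpha\wedge\omega_\varphi^{n-1}\ge e^{h/n}\omega_\varphi^n,\qquad
 \omega_\varphi\wedge\alpha^{n-1}\ge e^{-h/n}\alpha^n.
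\]
By the first of them, \eqref{eq:limit} and \eqref{eq:ddcg}, we have weakly on
$X^\circ$
\[
 \Delta_\varphi h=\tau^{-1}(\tr_\varphi\alpha-n)-nA+\bar\vartheta
 \ge\tau^{-1}h-\bar\xi.
\]
Choose $C$ with $\rho-C\le\varphi$, and put $h_a:=h+a(\rho-C-\varphi)\le h$ for
$a>0$. This function lies in $W^{1,2}_{\rm loc}(X^\circ)$ and satisfies
$\Delta_\varphi h_a\ge\tau^{-1}h_a-\bar\xi-an$. It tends to $-\infty$ at $Z$,
because $|\varphi|+|F|=o(|\rho|)$ and $u$ is bounded above. The weak maximum
principle gives $h_a\le\tau(\bar\xi+an)$. Letting $a\to0$, we get
$h\le\tau\bar\xi$.

The second mixed inequality now yields
\[
 \Sigma\ge\bigl[(\tau^{-1}+A)(n-\tau\bar\xi)-n\tau^{-1}\bigr]\alpha^n
 =(\bar\vartheta-\tau A\bar\xi)\alpha^n.
\]
By (P1), $\Sigma-\bar\vartheta'\alpha^n$ has total mass zero. Since
$\bar\vartheta'=\bar\vartheta+O(\tau)$, its negative part has mass $O(\tau)$.
This proves \eqref{eq:TV}.
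\end{proof}

\begin{lemma}\label{lem:slope}
If $p\in\cE(\omega')$ satisfies $u\le p\le u+L$ and $H'(p)<\infty$, then
\begin{equation}\label{eq:slope}
 \cM'^\chi(u)\le\cM'^\chi(p)+n\delta\bigl(E'(p)-E'(u)\bigr)+C\tau L.
\end{equation}
\end{lemma}

\begin{proof}
Put $z:=p-u$, $\alpha_p:=\omega'+dd^cp$ and
$T:=\sum_{k=0}^{n-1}\alpha_p^k\wedge\alpha^{n-1-k}$. Let $\mathcal N$ be the
entropy relative to $\mu_\delta$ minus $J'_\vartheta$, so that
\[
 \cM'^\chi=\mathcal N+\delta\Bigl(\int\rho\,\MA'+J'_\omega\Bigr).
\]
If $\delta>0$, all potentials involved are bounded, so the integral of $\rho$
is finite.

The density of $\MA'(u)$ with respect to $\mu_\delta$ is a constant multiple
of $e^g$, and $\Ent(\MA'(p)\,|\,\MA'(u))\ge0$. Integrating by parts, we get
\[
 \mathcal N(p)-\mathcal N(u)\ge\frac1{V'}\int z\,(dd^cg-\vartheta)\wedge T
       +\bar\vartheta'\bigl(E'(p)-E'(u)\bigr).
\]
Insert \eqref{eq:ddcg}. By \eqref{eq:monotone},
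$\int z\,\omega_\varphi\wedge T\le n\int z\,\omega_\varphi\wedge\alpha^{n-1}$.
For the same reason, each $V'^{-1}\int z\,\alpha_p^k\wedge\alpha^{n-k}$ differs
from $\int z\MA'(u)$ by at most $I'(u,p)$. Hence, by \eqref{eq:TV},
\[
 \mathcal N(p)-\mathcal N(u)
 \ge-\frac1{V'}\int z\,(\Sigma-\bar\vartheta'\alpha^n)-\frac C\tau I'(u,p)
 \ge-C\tau L-\frac C\tau I'(u,p).
\]
When $\delta>0$, the increment of $\int\rho\MA'+E'^\omega$ from $u$ to $p$ is
$V'^{-1}\int z\,(\omega+dd^c\rho)\wedge T$, which is nonnegative because
$z\ge0$. Since $\bar\omega'\le n$, we conclude in both cases that
\begin{equation}\label{eq:preslope}
 \cM'^\chi(p)-\cM'^\chi(u)\ge-n\delta\bigl(E'(p)-E'(u)\bigr)
      -C\tau L-\frac C\tau I'(u,p).
\end{equation}

Let $p_t$ be the geodesic from $u$ to $p$, so that $u\le p_t\le u+tL$. Apply
\eqref{eq:preslope} to $p_t$ and divide by $t$. By
Proposition~\ref{prop:convex} and (P4), it remains to show that
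$I'(u,p_t)=o(t)$; compare \cite{DL22}. The functions $z_t:=(p_t-u)/t\in[0,L]$
decrease to some $z_0$ as $t\downarrow0$, and
\[
 t^{-1}I'(u,p_t)\le\int z_t\MA'(u)-\int z_0\MA'(p_t).
\]
By convexity, the measures $\MA'(p_t)$ have bounded entropy relative to
$\mu_*$. So their densities are uniformly integrable, and they converge to
$\MA'(u)$ against every bounded Borel function. The right side therefore
tends to zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:inequality}}
\begin{proof}
By Lemma~\ref{lem:regularize},
$\varphi+\tau w\le u\le\varphi-\tau w+\tau^2\bar\xi$. As $\tau\to0$, it follows
that $u\to\varphi$ in $L^1$ and that $\sup u\to0$. The lower bound shows that
the convergence is strong in $\cE(2\omega)$. By (P1) and \eqref{eq:H},
\[
 \liminf_{\tau\to0}\cM'^\chi(u)\ge\cM^\chi(\varphi),\qquad E'(u)\to E(\varphi).
\]

Let $v^\tau\downarrow v$ be given by Lemma~\ref{lem:basic}(iv) for the form
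$\xi$, and put
\[
 L:=\tau^{-1/2},\qquad p:=P_{\omega'}(v^\tau,u+L).
\]
For small $\tau$ we have $u\le1\le v^\tau$, so $u\le p\le u+L$. Since
$w\le2\varphi$, we also have $u\ge w$. Thus $P_\omega(v,w+L)\le p\le v^\tau$,
and (P3) shows that $p\to v$ strongly in $\cE(2\omega)$. By (P3) and
$h\le\tau\bar\xi$,
\[
 \MA'(p)\le e^{v^\tau-v}\MA(v)+2\cdot\mathbf1_{\{w\le C-L\}}\MA(\varphi).
\]
The right side converges to $\MA(v)$ in total variation. The left side is a
probability measure, so it does too. Its density with respect to $\mu_*$ is
dominated by a fixed function in $L\log L$. Hence the entropy converges, and
$\cM'^\chi(p)\to\cM^\chi(v)$. Since $\tau L\to0$, \eqref{eq:inequality} follows
from \eqref{eq:slope}.

For the last assertion, take $\delta=0$ and $\chi=0$. As $\cM$ is unchanged by
constants, $\cM(\varphi)\le\cM(v)$ for all $v\in\cC$, and
Lemma~\ref{lem:basic}(ii) applies.
\end{proof}

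\section{Existence under properness}\label{sec:existence}
\subsection{Solving for the pseudo term \texorpdfstring{$P$}{P}}
As in \cite{BDL20,CC2}, we add a small positive twist to make the functional
coercive.

\begin{proposition}\label{prop:solutions}
Suppose that $\cM$ is bounded below. Let $\chi=\lambda\omega_\psi$, where
$\psi\in\mathcal S$ and $\lambda>0$. For every sufficiently small $\delta>0$,
the system \eqref{eq:approx} with $\vartheta$ as in \eqref{eq:vartheta} has
solutions of bounded size along a sequence $\eps_j\downarrow0$. They converge
as in Corollary~\ref{cor:compact} to a bounded potential $u_\delta$, and
\begin{equation}\label{eq:almostmin}
 \limsup_{\delta\to0}\cM^\chi(u_\delta)\le\inf_{\cE}\cM^\chi.
\end{equation}
\end{proposition}

\begin{proof}
Choose $A\ge1$ with $\theta+A\omega\ge0$, and consider \eqref{eq:approx} for
the forms
\[
 \vartheta_{s,\eps}:=s\vartheta-(1-s)A\omega_\eps,\qquad0\le s\le1.
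\]
As $\eps\to0$ they converge to $\theta+\delta\omega-\chi_s$, where
$\chi_s:=s\chi+(1-s)(\theta+(A+\delta)\omega)\ge0$. By
Lemma~\ref{lem:basic}(i) and the lower bound for $\cM$,
\begin{equation}\label{eq:coercive}
 \cM^{\chi_s}=s\cM^\chi+(1-s)\bigl(H+(A+\delta)J_\omega\bigr)\ge cJ_\omega-C,
\end{equation}
where $c>0$ and $C$ do not depend on $s$ or $\delta$.

\textbf{A priori bound.}
We claim that there are $\delta_0>0$ and $R_0$ with the following property.
If $0<\delta\le\delta_0$, then every sequence of solutions with
$\eps_j\downarrow0$, $s_j\in[0,1]$ and bounded size has
$\limsup\Lambda\le R_0$. To see this, let $\varphi$ be a limit given by
Corollary~\ref{cor:compact}, with $s_j\to s$. Fix $v\in\cC$ with $v\ge1$. By
Proposition~\ref{prop:inequality}, \eqref{eq:coercive} and
\eqref{eq:comparable},
\[
 cJ_\omega(\varphi)-C\le\cM^{\chi_s}(\varphi)
 \le C+n^2\delta J_\omega(\varphi).
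\]
For $n^2\delta_0\le c/2$ this bounds $J_\omega(\varphi)$, and then
$H(\varphi)$. The claim follows from \eqref{eq:sizelimit}.

\textbf{The fixed point problem.}
Fix $\delta\le\delta_0$ and $\eps>0$. For $P\in C^{2,\alpha}(Y)$, the theorem
of Aubin and Yau gives a unique $u=u(P)$ with
\[
 \MA_\eps(u)=e^{Au-P}\mu_{\delta,\eps}.
\]
The map $P\mapsto u$ is continuous into $C^{4,\alpha}$. On bounded sets of
$P$, the function $u$ is bounded in $C^{4,\alpha}$ and its metric is uniformly
positive. With $\eta:=\vartheta+A\omega_\eps$, define $\mathcal T(P)$ by
\[
 \Delta_u\mathcal T(P)=\bar\eta_\eps-\tr_u\eta,\qquad
 \int\mathcal T(P)\MA_\eps(u)=0.
\]
This is the twisted form of the equation for the term $P$ in the
pseudo-Calabi flow \cite{CZ,TZ}. By Schauder theory, $\mathcal T$ is a
continuous compact map of $C^{2,\alpha}(Y)$. If $P=s\mathcal T(P)$, then $P$
and $u$ are smooth, and $u-\sup u$ solves \eqref{eq:approx} for
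$\vartheta_{s,\eps}$, with $F=Au-P$. For arbitrary $P$, let $\Lambda(P)$ be the
size \eqref{eq:size} of $u-\sup u$, formed with $F=Au-P$. It is continuous in
$P$.

For $P=0$, compare $u$ with the solution of
$\MA_\eps(v)=\mathrm{const}\cdot\mu_{\delta,\eps}$. The maximum principle and
(P2) give $\Lambda(0)\le C(\delta)$. The claim therefore shows that, for all
small $\eps$, we have $\Lambda(0)<R_0+1$, and no solution of
$P=s\mathcal T(P)$ has $\Lambda(P)=R_0+1$. By the remark after
Proposition~\ref{prop:higher} and the normalization $\int P\MA_\eps(u)=0$, the
solutions with $\Lambda(P)\le R_0+1$ satisfy $\|P\|_{C^{2,\alpha}}<B$ for some
$B=B(\delta,\eps)$. Thus the bounded open set
\[
 \{P:\Lambda(P)<R_0+1,\ \|P\|_{C^{2,\alpha}}<B\}
\]
contains $0$, and its boundary contains no solution for any $s\in[0,1]$. The
Leray--Schauder theorem gives a fixed point of $\mathcal T$ in this set.

The limits $u_\delta$ have $J_\omega$ bounded independently of $\delta$, by the
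first step. So \eqref{eq:inequality} gives
$\limsup\cM^\chi(u_\delta)\le\cM^\chi(v)$ for every $v\in\cC$, and
\eqref{eq:almostmin} follows from Lemma~\ref{lem:basic}(ii).
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:var}(i),(ii) and Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:var}(i),(ii)]
By Proposition~\ref{prop:inequality}, a cscK potential is a minimizer. It
then also gives a bounded minimizing sequence.

Conversely, suppose that there is a minimizing sequence with $J_\omega\le B$.
Then $m:=\inf\cM$ is finite, by Lemma~\ref{lem:basic}(i), and
$\inf(\cM+\lambda J_\omega)\le m+\lambda B$. Apply
Proposition~\ref{prop:solutions} with $\chi=\omega/k$ and a sufficiently small
$\delta_k\le1/k$. We obtain $u_k$ with
\[
 \cM(u_k)+k^{-1}J_\omega(u_k)\le m+k^{-1}(B+1).
\]
So $J_\omega(u_k)\le B+1$ and $H(u_k)\le C$. By \eqref{eq:sizelimit}, there are
solutions $\tilde u_k$ of \eqref{eq:approx} with $\eps_k\downarrow0$, with
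$\|\tilde u_k-u_k\|_{L^1}\le1/k$, and with size bounded independently of $k$.
Their forms $\vartheta_k$ converge smoothly to $\theta$. The limit given by
Corollary~\ref{cor:compact} is cscK. This proves (ii).

Now let $\varphi$ be any minimizer, with $\sup\varphi=0$. Choose
$\psi_k\in\mathcal S$ converging strongly to $\varphi$. Then choose
$\lambda_k\to0$ so small that $\chi_k:=\lambda_k\omega_{\psi_k}$ is at most
$\omega$ and tends to zero in $C^\infty(Y)$. For small $\delta_k$,
Proposition~\ref{prop:solutions} gives $u_k$ with
\[
 \cM(u_k)+\lambda_kK(\psi_k,u_k)\le m+\lambda_k\bigl(K(\psi_k,\varphi)+k^{-1}\bigr).
\]
Hence $K(\psi_k,u_k)\to0$ and $\cM(u_k)\to m$, and so $u_k\to\varphi$ strongly.
Choose $\tilde u_k$ as before. Their limit is $\varphi$, which is therefore
cscK.
\end{proof}

In the last argument, the sizes $\Lambda(\tilde u_k)$ are bounded for large $k$
in terms of $m$ and $J_\omega(\varphi)$. This gives the following uniformity,
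which we need for uniqueness.

\begin{corollary}\label{cor:uniform}
The estimates \eqref{eq:sublog} and those of Proposition~\ref{prop:higher}
hold uniformly on every bounded set of minimizers normalized by $\sup=0$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $g\in G$, the pair $(g^*\omega,g^*\mu)$ is another choice of background
data in the same class. Changing the background changes $\cM$ by a constant.
So $\cM(g\cdot u)-\cM(u)$ does not depend on $u$, and defines a homomorphism
$G\to\R$. It vanishes because $\cM$ is bounded below. By properness, any
minimizing sequence can now be moved by $G$ to a bounded one, and
Theorem~\ref{thm:var}(ii) applies.
\end{proof}

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
Choose the metric on $K_X+D$ so that $\theta=\gamma-\omega$. Then
$\cM=H+J_\omega-J_\gamma$. If $\sup u=0$, then $E^\gamma(u)\le0$, and
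\eqref{eq:comparable} gives
$-J_\gamma(u)\ge\bar\gamma E(u)\ge-n\bar\gamma J_\omega(u)-C$. Hence
\[
 \cM\ge(1-n\bar\gamma-\kappa)J_\omega-C_\kappa.
\]
The hypothesis says that $n\bar\gamma<1$, so $\cM$ is proper. In the nef case,
take $\gamma=\eps\omega_0$. Then $V\to(2\pi)^n(K_X+D)^n>0$ as $\eps\to0$, and so
$\bar\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:toric}]
Choose all background data invariant under the compact torus, and solve the
fixed point problem among invariant functions. The lower bound for $\cM$ is
then used only on invariant potentials. It therefore suffices to show that
the restriction of $\cM$ to invariant potentials has a bounded minimizing
sequence. An invariant element of $\cC$ can be approximated by smooth
invariant potentials with convergence of $\cM$, by smoothing its density. In
view of Lemma~\ref{lem:basic}(ii), we may work with smooth potentials.

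Let $f$ be the symplectic potential of such a metric. Donaldson's formula
\cite{Don}, together with the Poincar\'e--Lelong formula for the divisors
$D_r$, gives
\[
 |\Delta|\,\cM=-\int_\Delta\log\det D^2f\,dx+\mathcal L_D(f)+\mathrm{const}.
\]
Adding an affine function to $f$ amounts to a torus translation and does not
change $\cM$. So we may assume $f\ge f(x_*)=0$. With
$d:=\operatorname{dist}(\cdot,\partial\Delta)$, we have
$\int d^2\tr D^2f\le2\int f$ by \cite[\S4.2]{TZ}. Jensen's inequality gives
$\int\log\det D^2f\le C+C\log(1+\int f)$. Thus $\cM\ge c'\int f-C$ with $c'>0$.
Finally, $J_\omega\le C\int f+C$ by \cite[\S2.5]{TZ}.
\end{proof}

\section{Uniqueness}\label{sec:uniqueness}
Let $\varphi_0,\varphi_1$ be cscK potentials with $E=0$, and let $\varphi_t$ be
the geodesic joining them. By Proposition~\ref{prop:convex}, every $\varphi_t$
is a minimizer. So it is cscK, with the uniform estimates of
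Corollary~\ref{cor:uniform}. Write $\omega_t:=\omega_{\varphi_t}$ and
$\MA(\varphi_t)=e^{F}\mu$, where $F$ now depends on $t$. By \eqref{eq:Fmoment},
$\int|F|\MA(\varphi_t)\le C$. Convexity in $t$ gives
\begin{equation}\label{eq:velocity}
 \frac{\varphi_t-\varphi_0}t\le v:=\dot\varphi_t\le\frac{\varphi_1-\varphi_t}{1-t}.
\end{equation}
Hence $|v|=o(|\rho|)$, locally uniformly in $t\in(0,1)$.

The geodesic is smooth on $X^\circ\times(0,1)$. Indeed, its difference
quotients in $t$ are locally bounded. They solve the linear fourth order
elliptic equation obtained by subtracting two cscK equations, whose
coefficients are locally bounded in every $C^k$. So all space derivatives of
$v$ are locally bounded. After mollifying in $t$, the homogeneous
Monge--Amp\`ere equation gives $\dot v=|\nabla v|_t^2$ in distributions, and
smoothness follows by iteration. Let $W:=\nabla^{1,0}_{\omega_t}v$ and
$dm:=\MA(\varphi_t)\,dt$.

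\begin{proposition}\label{prop:holomorphic}
The vector field $W$ is holomorphic on $X^\circ$ for every $t\in(0,1)$, and
$\omega(W,\overline W)$ is $m$-integrable locally in $t$.
\end{proposition}

The difficulty is that $v$ and $F$ are unbounded and $\rho$ need not be
integrable. We use the fact that $v$ is constant along the leaves of the
Monge--Amp\`ere foliation, and cut off in $v$ first.

\begin{proof}
Let $\xi_k:=\xi(\rho/k)$, where $\xi$ is smooth and nondecreasing, equal to $0$
on $(-\infty,-2]$ and to $1$ on $[-1,0]$. On $X^\circ$, the closed form
\[
 \gamma_k:=\omega+dd^c(ke^{\rho/k})
 =(1-e^{\rho/k})\omega
   +e^{\rho/k}\bigl(\omega_Y+k^{-1}i\partial\rho\wedge\bar\partial\rho\bigr)
\]
is positive, and
\begin{equation}\label{eq:cutoff}
 \pm dd^c\xi_k\le\frac Ck(\omega+\gamma_k),\qquad
 i\partial\xi_k\wedge\bar\partial\xi_k\le\frac Ck\gamma_k.
\end{equation}
Any product of $n$ forms among $\omega,\gamma_k,\omega_t$ has mass at most $V$.
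Fix $0\le\zeta\in C_c^\infty(0,1)$, and a smooth function $\kappa$ on $\R$ with
$\kappa(0)=0$, $0\le\kappa'\le1$ and $\kappa'$ compactly supported.

Let $\eta$ be $\gamma_k$ or a nonnegative admissible form, and let
$\tilde\kappa$ be the primitive of $\kappa$ vanishing at $0$. Using
$\dot v=|\nabla v|_t^2$ and
$\kappa(v)dd^cv=dd^c\tilde\kappa(v)-\kappa'(v)\,i\partial v\wedge\bar\partial v$,
we compute
\begin{align*}
 \frac d{dt}\int\xi_l\,\kappa(v)\tr_t\eta\;\omega_t^n
 ={}&\int\xi_l\,\kappa'(v)\,\eta(W,\overline W)\,\omega_t^n\\
 &+n(n-1)\int\tilde\kappa(v)\,dd^c\xi_l\wedge\eta\wedge\omega_t^{n-2}.
\end{align*}
On the support of $\xi_l$ we have $\tilde\kappa(v)=o(l)$. By
\eqref{eq:cutoff}, the last term tends to zero as $l\to\infty$. Hence
\begin{equation}\label{eq:firstidentity}
 \int\zeta\,\kappa'(v)\,\eta(W,\overline W)\,dm
 =-\int\zeta'\,\kappa(v)\tr_t\eta\,dm.
\end{equation}
For $\eta=\omega$ or $\gamma_k$, the right side is at most
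$n\|\kappa\|_\infty\|\zeta'\|_{L^1}$, independently of $k$.

For admissible $\eta\ge0$, let $\kappa'\uparrow1$. The right side converges, by
\eqref{eq:velocity} and (P1). By \eqref{eq:monotone},
\[
 E^\eta(\varphi_s)-E^\eta(\varphi_t)
 \le\int(\varphi_s-\varphi_t)\tr_t\eta\,\MA(\varphi_t).
\]
So the convex function $E^\eta(\varphi_t)$ has derivative
$\int v\tr_t\eta\,\MA(\varphi_t)$ wherever it is differentiable. Therefore
\begin{equation}\label{eq:energysecond}
 \int\zeta\,\eta(W,\overline W)\,dm=\int\zeta''E^\eta(\varphi_t)\,dt<\infty.
\end{equation}
By linearity this holds for $\eta=\theta$ as well.

Consider the operator
$\mathcal Lf:=\ddot f-2\operatorname{Re}W(\dot f)+dd^cf(W,\overline W)$. Since
$\dot F=\Delta_tv$ and $\Ric(\omega_t)=\theta-dd^cF$, the Bochner formula gives
\[
 \mathcal LF-\theta(W,\overline W)=|\bar\partial W|_t^2.
\]
Write $t=\sigma+\bar\sigma$ with $\sigma$ complex, and let
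$\Omega:=\omega+dd^c_{x,\sigma}\varphi_t$. Its kernel is spanned by
$\partial_\sigma-W$, and $\mathcal Lf\,dm$ corresponds to a constant multiple of
$dd^cf\wedge\Omega^n$. Since $(\partial_\sigma-W)v=0$, the form
$\kappa'(v)\Omega^n$ is closed. So $\mathcal L$ is symmetric with respect to
$\kappa'(v)\,dm$, and
\[
 \int\zeta\xi_k\,\kappa'(v)\,\mathcal LF\,dm
 =\int F\kappa'(v)\bigl[\zeta''\xi_k-2\zeta'\operatorname{Re}W(\xi_k)
      +\zeta\,dd^c\xi_k(W,\overline W)\bigr]dm.
\]
On the support of $\xi_k$ we have $|F|=o(k)$, and hence also
$\int_{\operatorname{supp}\xi_k}F^2dm=o(k)$. By \eqref{eq:cutoff} and
\eqref{eq:firstidentity}, the last term is $o(k)\cdot O(k^{-1})$. By the
Cauchy--Schwarz inequality, the middle term is $o(k^{1/2})\cdot O(k^{-1/2})$.
Let $k\to\infty$, and then $\kappa'\uparrow1$. With \eqref{eq:energysecond} we
obtain
\[
 \int\zeta\,|\bar\partial W|_t^2\,dm
 =\int\zeta''\bigl(H(\varphi_t)-E^\theta(\varphi_t)\bigr)dt
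 =\int\zeta''\cM(\varphi_t)\,dt=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}(iii)]
Differentiate $\iota_W\omega_t=i\bar\partial v$ in $t$. Since $\dot v=W(v)$ and
$W$ is holomorphic, we get $\partial_tW=0$. Near a general point of a component
of $D$, the coefficient of that component is positive, so \eqref{eq:sublog}
gives $\MA(\varphi_t)\ge c\,\omega^n$. Thus $W$ is square integrable there, by
Proposition~\ref{prop:holomorphic}, and it extends across $D$ outside a set of
codimension two. By normality, it extends to a holomorphic vector field on
$X$.

Let $g_s$ be the flow of $\operatorname{Re}W$. On $X^\circ$ we have
$\partial_t\omega_t=dd^cv=L_{\operatorname{Re}W}\omega_t$. Therefore
\[
 g_s^*\omega_t=\omega_{t+s}
\]
at every point whose trajectory stays in $X^\circ$. Almost every point has this
property, and the two currents charge no proper analytic subset. So the
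identity holds on $X$. By \eqref{eq:sublog}, the coefficient of a prime divisor
in $D$ is determined by the growth of $\omega_t^n$ at its general point. Hence
$g_s$ preserves $D$, and so $g_s\in G$. Letting $t\to0$ and $t+s\to1$ gives
$g_1^*\omega_{\varphi_0}=\omega_{\varphi_1}$.
\end{proof}

\end{document}
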